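# Pick matrices of proper maps between balls and the gap conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the gap conjecture of Huang, Ji and Yin for rational proper maps between complex balls, and Ebenfelt's sum of squares conjecture, in all dimensions. Both follow from a rank inequality, obtained by taking Schur complements in Pick matrices at mutually orthogonal points. We also prove D'Angelo's degree conjecture for maps $\mathbb B^n\to\mathbb B^N$ with $N\le n(n-1)$, and a degree bound of order $N^{n/(n-1)}$ for all $N$.

**Key Words:** proper holomorphic maps, Pick matrices, Hermitian sums of squares.

**2020 Mathematics Subject Classification:** 32H35, 15A63, 47B32.

## 1. Introduction and main results

A holomorphic map $F:\mathbb B^n\to\mathbb B^N$ between unit balls is called *proper* if $\|F(z)\|\to1$ as $\|z\|\to1$. Its *Pick matrices* are the matrices $[K_F(z_i,z_j)]$ formed from the kernel
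$$K_F(z,w)=\frac{1-\langle F(z),F(w)\rangle}{1-\langle z,w\rangle}.$$
For $n=1$ they are positive semidefinite. For a rational proper map in several variables their rank is bounded, but negative eigenvalues can occur.

**Example 1.1.** Let $F(z)=(z_1^3,\sqrt3\,z_1z_2,z_2^3)$ be Faran's map [F1]. With $x=z_1\bar w_1$ and $y=z_2\bar w_2$,
$$K_F=1+x+y+x^2-xy+y^2.$$
Thus some Pick matrices of $F$ have one negative eigenvalue, and none has more.

Throughout, $b_k=k(k+1)/2$. The *gap conjecture* of Huang, Ji and Yin [HJY1] concerns rational proper maps with
$$kn<N<(k+1)n-b_k. \tag{1.1}$$
It asserts that such a map is equivalent, under automorphisms of the balls, to $(G,0)$ with $G:\mathbb B^n\to\mathbb B^{kn}$. The range (1.1) is nonempty exactly when $n\ge b_k+2$.

The cases $k=1,2,3$ are theorems of Faran [F2], of Huang, Ji and Xu [HJX], and of Huang, Ji and Yin [HJY2]. For general $k$, Gao and Ng [GN1] obtained the shorter gaps $kn+k\le N\le(k+1)n-k^2-1$. Our first theorem proves the full conjecture.

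**Theorem 1.2.** *Let $k\ge1$ and $n\ge b_k+2$. Let $F:\mathbb B^n\to\mathbb B^N$ be a rational proper map with $N<(k+1)n-b_k$. Then:*

1. *The Pick matrices of $F$ are positive semidefinite, and their maximal rank $\rho$ is at most $k$.*
2. *The dimension $N_0$ of the affine span of $F(\mathbb B^n)$ satisfies $\rho n-b_{\rho-1}\le N_0\le\rho n$.*

*In particular $N_0\le kn$, and the gap conjecture holds.*

A real polynomial in $z,\bar z$ is a *sum of squares of rank $R$* if it equals $\sum_{i=1}^R|h_i(z)|^2$ for linearly independent holomorphic polynomials $h_i$. Ebenfelt [E] conjectured the alternative in the next theorem, and showed that it implies the gap conjecture.

**Theorem 1.3.** *Let $n\ge2$, and let $\kappa_0$ be the largest integer with $b_{\kappa_0}<n$. Let $A$ be a real polynomial on $\mathbb C^n$ such that $\|z\|^2A$ is a sum of squares of rank $R$. Then either*
$$R\ge(\kappa_0+1)n-b_{\kappa_0}-1, \tag{1.2}$$
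*or*
$$\kappa n-\kappa(\kappa-1)/2\le R\le\kappa n\quad\text{for some integer }0\le\kappa\le\kappa_0. \tag{1.3}$$
*If $n\ge13$ and (1.2) fails, then $A$ is itself a sum of squares.*

Grundmeier and Halfpap Kacmarcik [GH] treated the case in which $A$ is assumed to be a sum of squares. Diagonal $A$ in low dimensions were treated in [BG], [WYZ], and shorter gaps for general $A$ were found in [GN2].

D'Angelo conjectured that for $n\ge3$ a rational proper map has degree $d\le(N-1)/(n-1)$. Lebl and Peters [LP] proved this for monomial maps. The general bound of Meylan [M] and of D'Angelo and Lebl [DL1] is quadratic: $d\le N(N-1)/(4n-6)$. We obtain the following partial answer.

**Theorem 1.4.** *Let $n\ge2$, let $F:\mathbb B^n\to\mathbb B^N$ be a rational proper map of degree $d$, and put $E=(N-1)/(n-1)$. Then $d\le E+E^{n/(n-1)}$. If $N\le n(n-1)$, or if $d\le n$, then $d\le E$.*

The earlier results quoted above are the strongest known to me, though this account may miss very recent preprints. The proofs below do not depend on them.

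**Definition 1.5.** A *kernel* is a polynomial $A(z,w)$ in $z$ and $\bar w$. Its *rank* is the largest rank of a matrix $[A(z_i,w_j)]$, or equivalently the dimension of the span of the functions $A(\cdot,w)$. A Hermitian kernel is *reduced* if these functions have no common factor. It is *a form* if they are all linear and homogeneous.

Theorems 1.2 and 1.3 rest on the following inequality, which assumes no positivity.

**Theorem 1.6.** *Let $[z,w]$ be a nondegenerate Hermitian form on $\mathbb C^m$. Let $k\ge1$ and $m\ge2k+2$, with $m\ge2k+3$ if $k\ge3$. Let $A$ be a reduced Hermitian kernel of rank at least $k+2$ that is not a form. Then the rank $R$ of $[z,w]A(z,w)$ satisfies*
$$R\ge(k+2)m-2b_k-4. \tag{1.4}$$
*For $k=1$, moreover, $R\ge3m-5$.*

The conditions on $m$ hold whenever $m\ge b_k+3$.

The method comes from Bolotnikov, Kheifets and Rodman [BKR, Section 2]. They choose a nonsingular Pick block that already carries all the negative eigenvalues, and use its maximality to determine the structure of the Schur complement. Here the block is built from mutually orthogonal points. When it cannot be enlarged, its Schur complement acquires a factor $[z,w]$, and this forces $R$ to be large. The comparison of orthogonal subspaces through hyperplane restrictions, used in Sections 3 and 5, is an idea of Gao and Ng [GN1].

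Sections 2 and 3 prove Theorem 1.6. Theorems 1.2 and 1.3 are deduced in Section 4, and Theorem 1.4 is proved in Section 5. Section 6 states an open problem.

The numbers of positive and negative squares of a Hermitian kernel are denoted by $\mathrm{sq}_\pm$. "Generic" means outside a proper algebraic subset, with $\bar w$ treated as a holomorphic variable. The rank of a kernel cannot increase under restriction or passage to a limit. In an irreducible family of subspaces, the rank of the restriction is largest for generic members. For a space $\mathcal F$ of polynomials, put
$$\mathcal F^+=\operatorname{span}\{\ell f:\ f\in\mathcal F,\ \ell\text{ a linear form}\}.$$

## 2. Theorem 1.6: part of the proof

Let $X$ and $Y$ be vector spaces with a sesquilinear pairing $[z,w]$ of rank $\mu\ge2$. Call $(z_0,w_0)$ a *regular null pair* if $[z_0,w_0]=0$ while neither $[z_0,\cdot]$ nor $[\cdot,w_0]$ vanishes identically. These pairs form a dense open subset of an irreducible quadric. Hence a kernel not divisible by $[z,w]$ is nonzero at a generic regular null pair.

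The first lemma is due to Huang [H] for $t=1$ and to D'Angelo and Lebl [DL2] for higher powers. We prove the version we need.

**Lemma 2.1.** *If $B\ne0$ is a kernel on $X\times Y$ and $t\ge1$, then $[z,w]^tB$ has rank at least $\binom{\mu+t-1}{t}$. This number is $\mu$ for $t=1$ and $b_\mu$ for $t=2$.*

**Proof:** Increasing $t$, we may assume that $B(z_0,w_0)\ne0$ at a regular null pair. Choose coordinates with $[z,w]=\sum_{l\le\mu}x_l\bar y_l$, $x(z_0)=e_1$ and $y(w_0)=e_2$. Freeze any remaining coordinates at their values in $z_0,w_0$, and substitute
$$x=(1,\varepsilon^2\xi,\varepsilon x'),\qquad y=(\varepsilon^2\eta,1,\varepsilon y').$$
After division by $\varepsilon^{2t}$, the kernel tends to $B(z_0,w_0)(\bar\eta+\xi+\langle x',y'\rangle)^t$ as $\varepsilon\downarrow0$. By the multinomial theorem this limit has the stated rank. ∎

Part 1 of the next lemma is a case of Macaulay's estimate; compare [GH].

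**Lemma 2.2.** *Let $\mathcal F$ be a $\rho$-dimensional space of polynomials on $\mathbb C^a$, and let $1\le r\le\min(\rho,a)$.*

1. $\dim\mathcal F^+\ge ra-b_{r-1}$.
2. *Suppose that $r\ge2$ and that $\mathcal F$ is not $g\mathcal L$ for any polynomial $g$ and space $\mathcal L$ of linear forms. Then $\dim\mathcal F^+\ge ra-b_{r-2}-1$. For $r=2$, moreover, $\dim\mathcal F^+\ge2a$.*

**Proof:** Take a generic flag $U_1\subset\dots\subset U_a$ of linear subspaces, and put $c_i=\dim\mathcal F|_{U_i}$. If a nonzero element of $\mathcal F$ vanishes on $U_i$, we can adjoin a point where it does not vanish. Therefore
$$c_1\ge1,\qquad c_{i+1}\ge\min(\rho,c_i+1). \tag{2.1}$$
Let $\ell$ be an equation of $U_{i-1}$ in $U_i$. Restriction maps $(\mathcal F|_{U_i})^+$ onto $(\mathcal F|_{U_{i-1}})^+$ and annihilates $\ell\,\mathcal F|_{U_i}$. Hence
$$\dim(\mathcal F|_{U_i})^+\ge\dim(\mathcal F|_{U_{i-1}})^++c_i. \tag{2.2}$$
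Summing these inequalities proves part 1.

For part 2, remove the common factor of $\mathcal F$. We claim that
$$\dim(\mathcal F|_{U_2})^+\ge4,\qquad c_2\ge\min(\rho,3). \tag{2.3}$$
If $c_1\ge2$, this follows from (2.1) and (2.2).

If $c_1=1$, then $f(tz)/f(z)$ is the same for all nonzero $f\in\mathcal F$. Since there is no common factor, this quotient depends only on $t$. Thus $\mathcal F$ consists of homogeneous polynomials of one degree, which by hypothesis is at least two. The space $\mathcal F|_{U_2}$ contains two coprime elements. Their four products with the coordinates are independent, which gives the first inequality in (2.3).

Suppose that $\rho\ge3$ and $c_2=2$. The rational map $\mathbb P^{a-1}\dashrightarrow\mathbb P^{\rho-1}$ defined by $\mathcal F$ then takes lines into lines. The closure of its image contains its generic secants and lies in no hyperplane, so it equals $\mathbb P^{\rho-1}$. By Bertini's theorem a generic $f\in\mathcal F$ is irreducible. Two generic points of $\{f=0\}$ have distinct images, so the line joining them lies in $\{f=0\}$. Hence $f$ is linear, a contradiction. This proves (2.3).

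Now (2.1)–(2.3) give $\dim\mathcal F^+\ge4+\sum_{i=3}^a\min(r,i+1)$. This equals $2a$ for $r=2$ and $ra-b_{r-2}-1$ for $r\ge3$. ∎

From now on, orthogonality in $\mathbb C^m$ refers to $[z,w]$. The next lemma is the Schur complement argument.

**Lemma 2.3.** *Let $A$ be a kernel on $\mathbb C^m\times\mathbb C^m$ of rank at least $r$, where $2r\le m$. Then there are orthogonal subspaces $Z,W$ of the same dimension $j\le r$ such that $A$ has rank at least $j$ on $Z\times W$, and either $j=r$ or*
$$\operatorname{rank}\big([z,w]A\big)\big|_{W^\perp\times Z^\perp}\ge j(m-2j)+b_{m-2j}. \tag{2.4}$$

**Proof:** We construct bases $z_1,\dots,z_j$ of $Z$ and $w_1,\dots,w_j$ of $W$, together with a decomposition
$$A(z,w)=\sum_{i=1}^jf_i(z)\overline{g_i(w)}+A_j(z,w)\quad\text{on }W^\perp\times Z^\perp. \tag{2.5}$$
We require that the matrices $[f_i(z_l)]$ and $[g_i(w_l)]$ be triangular and invertible, that $A_j$ vanish when $z=z_l$ or $w=w_l$, and that $\operatorname{rank}A_j\ge r-j$. These conditions imply that $A$ has rank at least $j$ on $Z\times W$. Start with $j=0$ and $A_0=A$.

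Let $j<r$, and put $s=r-j$. The pairing on $W^\perp\times Z^\perp$ has rank $\mu=m-2j\ge2s$.

Assume first that $[z,w]$ does not divide $A_j$. We claim that there is a regular null pair $(z',w')$ in $W^\perp\times Z^\perp$ such that $A_j(z',w')\ne0$ and $A_j$ retains rank at least $s$ on $\{z\perp w'\}\times\{w\perp z'\}$.

For $s=1$ the first condition implies the second. For $s\ge2$, both conditions are open on an irreducible variety, so it suffices to satisfy the second alone. Choose points with $[A_j(p_i,q_l)]_{i,l=1}^s$ nonsingular. Since $\mu\ge s+2$, we can choose $w'$ orthogonal to all $p_i$, and then $z'$ orthogonal to $w'$ and all $q_l$, so that the pair is regular. This proves the claim.

Put $z_{j+1}=z'$ and $w_{j+1}=w'$. Regularity gives $z'\notin Z$ and $w'\notin W$. On the smaller subspaces, which contain $z'$ and $w'$, form the Schur complement
$$A_{j+1}(z,w)=A_j(z,w)-\frac{A_j(z,w')A_j(z',w)}{A_j(z',w')}.$$
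Its rank is at least $s-1$, and the other requirements persist.

If the construction does not reach $j=r$, it therefore stops with $A_j=[z,w]B$ and $B\ne0$. Write the pairing as $\sum_{l\le\mu}x_l\bar y_l$, where $x=0$ defines $Z$ in $W^\perp$ and $y=0$ defines $W$ in $Z^\perp$. Then
$$[z,w]A=\sum_{i,l}x_lf_i(z)\,\overline{y_lg_i(w)}+[z,w]^2B.$$
The $j\mu$ functions $x_lf_i$ are independent modulo the ideal $(x)^2$, and the functions $y_lg_i$ are independent modulo $(y)^2$. The last term lies in $(x)^2$ and in $(\bar y)^2$. Hence the ranks of the two summands add, and Lemma 2.1 gives (2.4). ∎

## 3. Proof of Theorem 1.6

Put $P=[z,w]A$, and let $\mathcal H$ be the span of the functions $P(\cdot,w)$. Let $D(a)=\dim\mathcal H|_U$ for a generic $a$-dimensional subspace $U$. For any subspace $U$, put
$$\mathcal F_U=\operatorname{span}\{A(\cdot,w)|_U:\ w\in U^\perp\}.$$

**Lemma 3.1.**

1. $\mathcal F_U^+\subseteq\mathcal H|_U$.
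2. $R\ge D(a)+D(m-a)$.
3. *If $Z,W$ are orthogonal and $j$-dimensional, the rank of $P$ on $W^\perp\times Z^\perp$ is at most $R-2D(j)$.*

**Proof:** For $z\in U$ and $w\in U^\perp$, the derivative of $P(z,w+tv)$ with respect to $\bar t$ at $t=0$ is $[z,v]A(z,w)$. This proves part 1.

Write $P(z,w)=(h(z),h(w))$, where $(\cdot,\cdot)$ is a nondegenerate Hermitian form on $\mathbb C^R$ and the values of $h$ span $\mathbb C^R$. Let $h[U]$ be the span of $h(U)$. Its dimension is $\dim\mathcal H|_U$, and $h[U]\perp h[U^\perp]$. This proves part 2.

Similarly, $\dim h[W^\perp]\le R-\dim h[W]$, and the subspace $h[Z]$ of $h[W^\perp]$ is orthogonal to $h[Z^\perp]$. This proves part 3 for generic flags $Z\subseteq W^\perp$, and hence for all of them. ∎

**Lemma 3.2.** *Let $A$ be reduced and not a form, and let $R<b_m$. Suppose that $\dim\mathcal F_Z\ge j$ for generic $j$-dimensional $Z$. Then*
$$2D(j)\ge j^2+3j-4+\varepsilon_j, \tag{3.1}$$
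*where $\varepsilon_j=2$ for $j\le2$ and $\varepsilon_j=0$ for $j\ge3$.*

**Proof:** The cases $j=0,1$ are immediate. For $j\ge2$, Lemmas 3.1(1) and 2.2(2) give the result, unless $\mathcal F_Z=g\mathcal L$ with $\mathcal L$ the space of all linear forms on $Z$. Assume that we are in this case.

Since $A$ is not a form, it has a nonzero homogeneous component $A_e$ of degree $e\ne1$ in $z$. The kernel $[z,w]A_e$ is a homogeneous component of $P$, so its rank is less than $b_m$. By Lemma 2.1, $[z,w]$ does not divide $A_e$. Hence $A_e$ is not identically zero on $Z\times Z^\perp$ for generic $Z$. It follows that $g$ is nonconstant.

Let $\Gamma\subset Z$ be an irreducible component of $\{g=0\}$. The subspace $g\mathcal L^+$ of $\mathcal H|_Z$ has dimension $b_j$ and vanishes on $\Gamma$. It suffices to prove that
$$\dim\mathcal H|_\Gamma\ge j-1, \tag{3.2}$$
since then $2D(j)\ge j^2+3j-2$.

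The common zeros of the functions $A(\cdot,w)$ have codimension at least two in $\mathbb C^m$, and also in a generic $Z$. Thus $P(\cdot,w)|_\Gamma\ne0$ for generic $w$.

Consider the tuples $(p_1,\dots,p_{j-2},w)$ in which the $p_i\in\Gamma$ are linearly independent and orthogonal to $w$. They form a vector bundle over an irreducible variety, and so an irreducible variety. A generic $w$ occurs in such a tuple, because $\Gamma\cap w^\perp$ has dimension $j-2$.

If (3.2) failed, evaluation at the $p_i$ would be injective on $\mathcal H|_\Gamma$ for a generic tuple. But the nonzero function $P(\cdot,w)|_\Gamma$ vanishes at all of them. ∎

**Proof of Theorem 1.6:** Let $M$ be the right side of (1.4). For $0\le j\le k$, put $t=k-j$ and $\sigma=m-2k-2\ge0$. Expanding both sides shows that
$$(j^2+3j-4+\varepsilon_j)+j(m-2j)+b_{m-2j}=M+t^2+t\sigma+b_\sigma-1+\varepsilon_j. \tag{3.3}$$
The right side is at least $M$, because the case $t=\sigma=0$ is allowed only for $k\le2$. For $k=1$ it is at least $M+1=3m-5$. The case $j=0$ shows that $b_m$ exceeds both required bounds. We may therefore assume that $R<b_m$.

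Apply Lemma 2.3 with $r=k+1$. For the resulting $j$, a generic $j$-dimensional $Z$ satisfies $\dim\mathcal F_Z\ge j$, so (3.1) holds. If $j\le k$, then Lemma 3.1(3) and (2.4) show that $R$ is at least the left side of (3.3), and we are done.

Suppose that $j=r$, and let $r<a\le m-r$. There is an $a$-dimensional subspace between $Z$ and $W^\perp$, so $\dim\mathcal F_U\ge r$ for generic $U$ of dimension $a$. By (2.1), the functions $A(\cdot,w)|_U$, $w\in\mathbb C^m$, span at least $r+1$ dimensions. Thus for generic $w$ the space
$$[\cdot,w]\,\big(\mathcal F_U+\mathbb C\,A(\cdot,w)|_U\big)$$
has dimension at least $r+1$. It lies in $\mathcal H|_U$ and vanishes on the generic hyperplane $U\cap w^\perp$. Hence $D(a)\ge D(a-1)+r+1$. By Lemma 3.1(2) and (3.1),
$$R\ge D(r)+D(m-r)\ge2D(r)+(r+1)(m-2r)\ge M+\varepsilon_r.$$
Since $\varepsilon_r=2$ when $k=1$, both assertions follow. ∎

## 4. Theorems 1.2 and 1.3: proofs

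**Lemma 4.1.** *Let a Hermitian kernel $A$ have signature $(p,q)$ and rank $\rho=p+q$, and let $[z,w]$ have signature $(p',q')$ on $\mathbb C^m$. Let $\mathcal F$ be the span of the $A(\cdot,w)$, and put $s=\rho m-\dim\mathcal F^+$. Then $P=[z,w]A$ satisfies*
$$0\le pp'+qq'-\mathrm{sq}_+P\le s,\qquad 0\le pq'+qp'-\mathrm{sq}_-P\le s.$$
*If $1\le\rho\le m$, then $s\le b_{\rho-1}$.*

**Proof:** Write $A=\sum_{i=1}^\rho\pm f_i(z)\overline{f_i(w)}$. The tensor product of the two forms on $\mathbb C^\rho\otimes\mathbb C^m$ has signature $(pp'+qq',\,pq'+qp')$. The signature of $P$ is that of its restriction to the span of the vectors $f(z)\otimes z$. This span has codimension $s$, so the inequalities follow by interlacing. The last assertion is Lemma 2.2(1). ∎

**Proof of Theorem 1.3:** We may assume that $A\ne0$. Polarize $A$ to a Hermitian kernel of signature $(p,q)$ and rank $\rho$. Removing a factor $g(z)\overline{g(w)}$ changes no signature, so we may assume that $A$ is reduced.

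If $q=0$, then $R=\dim\mathcal F^+\le\rho n$. Lemma 2.2(1) gives (1.3) when $\rho\le\kappa_0$, and (1.2) otherwise.

Let $q\ge1$. Since $A(z,z)\ge0$, the kernel $A$ is not a form. Lemma 4.1 gives
$$s\ge qn,\qquad R\ge pn-s. \tag{4.1}$$
If $\rho\le\kappa_0+1$, then $s\le b_{\kappa_0}<n$, which is impossible. Hence $\rho\ge\kappa_0+2$.

Suppose that (1.2) and (1.3) both fail. By Lemma 2.1, $R\ge n$. Therefore
$$kn<R<(k+1)n-b_k\quad\text{for some }1\le k\le\kappa_0. \tag{4.2}$$
If $k<\kappa_0$, then $n\ge b_{k+1}+1=b_k+k+2$. If $k=\kappa_0$, the inequality $R>kn$ and the failure of (1.2) give $n\ge b_k+3$. In both cases Theorem 1.6 applies, and
$$R\ge(k+1)n-b_k+(n-b_k-4). \tag{4.3}$$
For $k=\kappa_0$ this implies (1.2). For $2\le k<\kappa_0$ it contradicts (4.2). For $k=1$ we have $n\ge4$, and $R\ge3n-5\ge2n-1$ contradicts (4.2). This proves the alternative.

For the final assertion, let $n\ge13$, $q\ge1$ and $k=\kappa_0$. We must prove (1.2). If $n\ge b_k+3$, it follows from (4.3). Otherwise $k\ge5$, and $n\ge b_k+1\ge2k+5$.

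If $\rho\ge k+3$, apply Theorem 1.6 with $k+1$ in place of $k$. The resulting bound exceeds the right side of (1.2) by
$$2n+b_k-2b_{k+1}-3\ge\tfrac12(k+1)(k-4)-1>0.$$
If $\rho=k+2$, Lemma 2.2(2) gives $s\le b_k+1\le n$. Then (4.1) forces $q=1$ and $R\ge(k+1)n-b_k-1$. ∎

Now let $F:\mathbb B^n\to\mathbb B^N$ be a rational proper map of degree $d$. Equip $\mathbb C^{n+1}$ and $\mathbb C^{N+1}$ with the forms
$$[z,w]=z_0\bar w_0-\sum_{i\ge1}z_i\bar w_i.$$
Homogenizing the denominator and numerator of $F$ gives a map $h:\mathbb C^{n+1}\to\mathbb C^{N+1}$. Its components are homogeneous of degree $d$ and have no common factor. Since $[h(z),h(z)]$ vanishes on the cone $[z,z]=0$, we have
$$P(z,w):=[h(z),h(w)]=[z,w]A(z,w). \tag{4.4}$$
Here $A$ is Hermitian and homogeneous of degree $d-1$ in $z$.

On the ball, $A$ and $K_F$ differ only by the denominator of $F$ and its conjugate. Thus they have the same signature. A subspace containing a positive vector is nondegenerate, so $P$ has signature $(1,N_0)$.

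**Lemma 4.2.** *Let $Z\subset\mathbb C^{n+1}$ be a two-dimensional subspace containing a positive vector. Then $A$ is positive semidefinite on $Z\times Z$. If $h$ has no zero in $Z\setminus\{0\}$, then $A$ has rank $d$ there.*

**Proof:** On $Z$, the map $h$ defines a holomorphic map of the disk into $\mathbb B^N$. Positivity of its Pick kernel gives the first assertion.

Let $\mathcal F$ be the span of the $A(\cdot,w)|_Z$, $w\in Z$, and let $\rho=\dim\mathcal F$. Since $P$ has one positive square on $Z$, Lemma 4.1 gives $s\ge\rho-1$. Thus $\dim\mathcal F^+\le\rho+1$.

We claim that a space of homogeneous polynomials in $\zeta_1,\zeta_2$ with this property equals $gS_{\rho-1}$, where $S_i$ is the space of all homogeneous polynomials of degree $i$. This is clear for $\rho=1$. In general, the space
$$\mathcal F_1=\{f:\ \zeta_1f,\zeta_2f\in\mathcal F\}\cong\zeta_1\mathcal F\cap\zeta_2\mathcal F$$
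has dimension at least $\rho-1$, and $\mathcal F_1^+\subseteq\mathcal F$. Since $\dim\mathcal F_1^+>\dim\mathcal F_1$, we get $\dim\mathcal F_1=\rho-1$ and $\mathcal F_1^+=\mathcal F$. The claim follows by induction.

At a zero $z\ne0$ of $g$, the vector $h(z)$ would be orthogonal to the nondegenerate span of $h(Z)$, and so would vanish. Thus $g$ is constant and $\rho=d$. ∎

**Proof of Theorem 1.2:** Let $A$ in (4.4) have signature $(p,q)$ and rank $\rho$. It is reduced, since the components of $h$ have no common factor. Lemma 4.2 shows that $A(z,z)\ge0$ for all $z$. Hence $p\ge1$, and if $A$ is a form, then $q=0$ and $\rho\le n+1$.

Suppose that $A$ is not a form. If $\rho\ge k+2$, Theorem 1.6 with $m=n+1\ge b_k+3$ gives
$$N_0+1\ge(k+1)m-b_k-1=(k+1)n-b_k+k.$$
This contradicts the hypothesis on $N$. Hence $\rho\le k+1$, and $s\le b_k<n$. Lemma 4.1 gives $1\ge p+qn-s$, so again $q=0$.

In both cases Lemma 4.1 yields $\rho n-b_{\rho-1}\le N_0\le\rho n$. The left side is nondecreasing for $\rho\le n+1$, and it exceeds $N$ at $\rho=k+1$. Therefore $\rho\le k$.

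Finally, an automorphism of $\mathbb B^N$ carries the affine slice containing $F(\mathbb B^n)$ onto $\mathbb B^{N_0}\times\{0\}$. ∎

## 5. A degree estimate

We keep the notation of (4.4), and let $\mathcal H$ be the span of the components of $h$. For a generic two-dimensional subspace $Z$, write
$$\dim\mathcal H|_Z=e+1,\qquad \delta=d-e\ge0.$$
Thus $\delta$ is the codimension of $\mathcal H|_Z$ in $S_d$.

**Lemma 5.1.** $(n-1)e\le N-1$.

**Proof:** Choose a null vector $p\ne0$, and mutually orthogonal vectors $v_1,\dots,v_{n-1}\in p^\perp$ with $[v_i,v_i]=-1$. Put $Z_i=\operatorname{span}(p,v_i)$.

The degenerate two-dimensional subspaces separate the Grassmannian, so they lie in no proper algebraic subset. They form one orbit of the connected group $U(1,n)$. By real analyticity, we can therefore move our configuration so that all $Z_i$ are generic at once.

Then $h(p)$ is a nonzero null vector, and $h(Z_i)\subset h(p)^\perp$. In the definite $(N-1)$-dimensional space $h(p)^\perp/\mathbb Ch(p)$, the images of the $h(Z_i)$ span $n-1$ mutually orthogonal subspaces of dimension $e$. ∎

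**Lemma 5.2.** *If $\delta>0$, there is a set $\mathcal M$ of $\delta$ monomials of one degree in $n+1$ variables whose products with the variables comprise at most $d$ distinct monomials.*

**Proof:** Fix a generic $Z$ satisfying both hypotheses of Lemma 4.2. Take coordinates $z_1,\dots,z_{n+1}$ in which $Z=\operatorname{span}(e_1,e_2)$. Replace $\bar w$ by linear coordinates $u$ such that $[z,w]=\sum z_iu_i$. The space
$$\mathcal G=\operatorname{span}\{A(z,\cdot):\ z\in Z\}$$
of polynomials in $u$ has dimension $d$, by Lemma 4.2.

Parametrize nearby subspaces as $Z_T=\{(\zeta,T\zeta):\zeta\in\mathbb C^2\}$, where $T=(T_{la})$, $l\ge3$, $a=1,2$. On $Z_T$ the pairing is $\zeta_1v_1+\zeta_2v_2$, where
$$v_a=u_a+\sum_{l\ge3}T_{la}u_l.$$
Let $\lambda$ be a linear functional on $S_d$ that annihilates $\mathcal H|_{Z_T}$, and put
$$g_a=\lambda\big(\zeta_aA(\zeta,T\zeta;u)\big).$$
By (4.4), $v_1g_1+v_2g_2=0$. Hence
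$$g_1=v_2B,\qquad g_2=-v_1B \tag{5.1}$$
for a homogeneous polynomial $B(u)$. The functions $A(\cdot,w)|_{Z_T}$ span $S_{d-1}$, so the map $\lambda\mapsto B$ is injective. Its image $\mathcal B_T$ has dimension $\delta$.

Take $0\ne B\in\mathcal B_0$. Let $\beta$ be its *initial part*, meaning its component of lowest degree in $(u_1,u_2)$, and let $i$ be that degree. The spaces $\mathcal B_T\cap(v_1,v_2)^i$ have constant dimension near $T=0$, because $Z$ is generic. We can therefore extend $\lambda$ and $B$ to holomorphic families $\lambda_T$ and $B_T$ satisfying (5.1), with $B_T\in(v_1,v_2)^i$.

Write $\partial_{la}$ for $\partial/\partial T_{la}$ at $T=0$, with $u$ fixed. In $\partial_{l2}g_1-\partial_{l1}g_2$, the two terms $\lambda(\zeta_1\zeta_2\,\partial A/\partial z_l)$ cancel. The remaining terms are linear functionals applied to $A(\cdot,u)|_Z$, so they belong to $\mathcal G$. By (5.1),
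$$2u_lB+u_1\partial_{l1}B_T+u_2\partial_{l2}B_T\in\mathcal G\qquad(l\ge3). \tag{5.2}$$
Writing $B_T$ in the variables $v_1,v_2,u_3,\dots,u_{n+1}$ shows that
$$\partial_{la}B_T\equiv u_l\,\partial\beta/\partial u_a\pmod{(u_1,u_2)^i}.$$
By Euler's identity, the initial part of (5.2) is $(i+2)u_l\beta$. Also $u_1B,u_2B\in\mathcal G$, by (5.1).

We have shown that $(\operatorname{in}\mathcal B_0)^+\subseteq\operatorname{in}\mathcal G$, where $\operatorname{in}$ denotes the span of the initial parts. The spaces $\operatorname{in}\mathcal B_0$ and $\operatorname{in}\mathcal G$ have dimensions $\delta$ and $d$. Take for $\mathcal M$ the set of leading monomials of $\operatorname{in}\mathcal B_0$ in any monomial order. ∎

**Proof of Theorem 1.4:** By Lemma 5.1, $e\le E$. If $\delta=0$, then $d\le E$.

Let $\delta>0$. Omit the last exponent to identify $\mathcal M$ with a subset of $\mathbb Z^n$. By Lemma 5.2, at most $d-\delta=e$ points of $\bigcup_{i=1}^n(\mathcal M+e_i)$ lie outside $\mathcal M$.

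A point of $\mathcal M$ with largest coordinate sum produces $n$ such points, so $e\ge n$. Consequently $d\ge n+1$ and $N\ge n(n-1)+1$. This proves the second assertion.

Let $\pi_i$ be the projection along $e_i$. Each line in direction $e_i$ that meets $\mathcal M$ contains a point of $(\mathcal M+e_i)\setminus\mathcal M$. Hence $|\pi_i\mathcal M|\le e$. The Loomis–Whitney inequality [LW],
$$|\mathcal M|^{n-1}\le\prod_{i=1}^n|\pi_i\mathcal M|,$$
gives $\delta\le e^{n/(n-1)}$. Therefore $d=e+\delta\le E+E^{n/(n-1)}$. ∎

## 6. An open problem

Theorem 1.4 does not settle D'Angelo's conjecture when $N>n(n-1)$ and $d>n$. By Lemma 5.1, a positive answer to the following question would do so.

**Problem 6.1.** For $n\ge3$, does every rational proper map of degree $d$ send a generic line onto a rational normal curve of degree $d$? Equivalently, is $\delta$ always zero?

For $n=2$ the answer is negative. The map in Example 1.1 has $d=N=3$, so $\delta\ge1$.
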